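# Satisfiable CSPs beyond group equations: tight thresholds without associativity, and perfect completeness with soundness $O(k^2/2^k)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhangale and Khot determined the approximability of satisfiable linear equations over finite groups. We prove a tight NP-hardness theorem for every $k$-ary predicate that supports a $(k-1)$-wise uniform distribution, with no group structure assumed. It contains their theorem and extends it to all finite loops. We also prove a perfect-completeness analogue of Chan's theorem. It shows that satisfiable Boolean Max-$k$-CSP is NP-hard to approximate within $O(k^2/2^k)$, improving Huang's bound $2^{\tilde O(k^{1/3})}/2^k$.

## 1. Introduction

### 1.1 Previous results

**Equations.** Bhangale and Khot [BK] proved that, given a satisfiable 3-LIN instance over a finite non-abelian group $G$, it is NP-hard to satisfy a fraction $1/|[G,G]|+\varepsilon$ of the equations. This is optimal.

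Bhangale and Zhang [BZ] studied the constraints $x_1\cdots x_k\in S$. Let $H_S$ be the smallest subgroup that contains $[G,G]$ and has $S$ inside one coset. They gave an $|S|/|H_S|$-approximation on satisfiable instances, and proved it optimal *provided that $S^{-1}S$ generates $H_S$*. For wider classes of predicates, [BKM, BKLM] give dictatorship tests rather than NP-hardness.

**Three queries.** By [BK], NP has three-query PCPs over $q$ symbols with perfect completeness and soundness $1/q+\varepsilon$ when $q$ is the order of a perfect group. For general $q$, Engebretsen and Holmerin [EH] obtained $1/q+1/q^2+\varepsilon$.

**Many queries.** Boolean Max-$k$-CSP has an $\Omega(k/2^k)$-approximation [CMM]. Chan [Ch] proved matching hardness on *almost* satisfiable instances. On satisfiable instances, the best NP-hardness factor I know is Huang's $2^{\tilde O(k^{1/3})}/2^k$ [Hu]. The factor $O(k/2^k)$ is known under the V Label Cover conjecture [BG].

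We do not use the recent proofs of the Unique Games and $d$-to-1 conjectures [OA, FMW], and I know of no derivation of our results from them.

### 1.2 New results

A *literal* over a finite alphabet $\Sigma$ is a permutation of $\Sigma$ applied to a variable. An *instance* is a distribution on $k$-tuples of literals. Our hard instances are $k$-partite: different positions use disjoint sets of variables. An assignment induces an *answer distribution* on $\Sigma^k$. Weights can be rounded to multiplicities with arbitrarily small loss in soundness and none in completeness.

Let $\mu$ be a distribution on $\Sigma^k$.

- A *character* of $\mu$ is a tuple of unimodular functions $\chi_j:\Sigma\to\mathbb C$ with $\prod_j\chi_j(x_j)=1$ on $\operatorname{supp}\mu$.
- Two symbols lie in the same *$j$-class* if, for every character, $\chi_j$ agrees on them.
- A *cell* is a product of one $j$-class for each $j$.
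- A *literal family* $N_j$ is a set of permutations such that, for each $x$ and uniformly random $\tau\in N_j$, the symbol $\tau(x)$ is uniform on the $j$-class of $x$.

**Theorem 1.** Let $k\ge3$, and suppose that any $k-1$ coordinates of $\mu$ are uniform on $\Sigma^{k-1}$. Fix literal families $N_j$ and $\varepsilon>0$. For $k$-partite instances using $N_j$ in position $j$, it is NP-hard to distinguish:

- **Yes:** some answer distribution is supported on $\operatorname{supp}\mu$.
- **No:** every answer distribution is within total variation distance $\varepsilon$ of a distribution that is constant on each cell.

So for every predicate $P\supseteq\operatorname{supp}\mu$, it is NP-hard on satisfiable instances to beat the largest density of $P$ in a cell by $\varepsilon$. This is tight for these instances, since random values from the classes of the best cell attain that density.

A *loop* is a set with a multiplication that has an identity and whose table is a Latin square. Every Latin square becomes a loop after its rows and columns are relabelled. For a nonempty subset $S$ of a finite loop $Q$, let $H_S$ be the common kernel of all homomorphisms from $Q$ to the unit circle that are constant on $S$. For groups this is the subgroup defined above.

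**Corollary 2.** Let $k\ge 3$ and $\varepsilon>0$.

**(a)** For every finite loop $Q$ and nonempty $S\subseteq Q$, consider satisfiable systems of constraints
$$(\cdots((c_1x_1)(c_2x_2))\cdots)(c_kx_k)\in S,$$
each with constants $c_j\in Q$ and $k$ distinct variables. A fraction $|S|/|H_S|$ can be satisfied in polynomial time. Satisfying $|S|/|H_S|+\varepsilon$ is NP-hard.

**(b)** If $\mu$ is as in Theorem 1 and has only constant characters, then every $P\supseteq\operatorname{supp}\mu$ is approximation resistant on satisfiable instances.

**(c)** For every $q\ge5$, NP has nonadaptive three-query PCPs over $q$ symbols with perfect completeness and soundness $1/q+\varepsilon$.

The theorem of [BK] is the case of (a) where $Q$ is a group and $S=\{1\}$. Even for groups, (a) is new: it removes the extra hypothesis of [BZ].

The second theorem needs only pairwise independence, but requires translation invariance.

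**Theorem 3.** Let $A$ be a finite abelian group and $k\ge3$. Let $C\le A^k$ project onto $A^2$ on every pair of coordinates. Suppose $P\subseteq A^k$ satisfies $P+C=P$, and $P-P$ generates $A^k$. For every $\varepsilon>0$ and instances with literals $x+a$, it is NP-hard to distinguish:

- **Yes:** some answer distribution is supported on $P$.
- **No:** every answer distribution is within $\varepsilon$ of uniform.

The generation hypothesis is necessary unless $\mathrm P=\mathrm{NP}$. Without it, Gaussian elimination distinguishes the two cases.

**Corollary 4.** For every $k\ge3$, some Boolean $k$-ary predicate with at most $2k(k+1)$ accepting inputs is approximation resistant on satisfiable instances. Hence NP has nonadaptive PCPs that read $k$ bits, with perfect completeness and soundness
$$\frac{2k(k+1)}{2^k}+\varepsilon .$$
Over $\mathbb F_p$, with $p$ prime, soundness $(k+1)p^{d-k}+\varepsilon$ is achievable whenever $(p^d-1)/(p-1)\ge k$.

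A factor $O(k)$ remains between Corollary 4 and the algorithm of [CMM]. We do not close this gap.

### 1.3 Proofs of the corollaries

**Corollary 2(a).** Take $\mu$ uniform on $P=\{x:x_1\cdots x_k\in S\}$, with products bracketed from the left. The product is bijective in each argument, so any $k-1$ coordinates are uniform.

Take a character, normalized so that $\chi_j(1)=1$ for $j<k$. The admissible values of $x_k$ depend only on $x_1\cdots x_{k-1}$. Hence $\prod_{j<k}\chi_j(x_j)=\psi(x_1\cdots x_{k-1})$ for some function $\psi$. Setting all but one, or all but two, of the variables to $1$ shows that $\chi_j=\psi$ for $j<k$ and that $\psi$ is a homomorphism. Solving $wz=s$ for $w$ gives $\chi_k(z)=\psi(z)\overline{\psi(s)}$ for every $s\in S$. So $\psi$ is constant on $S$. Conversely, each such $\psi$ gives a character.

Thus the classes are the fibres of the map from $Q$ to the abelian group $Q/H_S$. Left multiplications by elements of $H_S$ form a literal family. The density of $P$ in each cell is $0$ or $|S|/|H_S|$, so Theorem 1 gives the hardness.

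For the algorithm, follow [BK, BZ]: solve the induced linear system over $Q/H_S$ and lift each variable at random. Derandomize by conditional expectations.

**Corollary 2(b).** There is only one cell, and cyclic shifts form a literal family.

**Corollary 2(c).** On $\mathbb Z_q$, take the rows $y\mapsto y$, $y\mapsto y+1$ and $y\mapsto\phi(y)$, where $\phi(0)=4$, $\phi(1)=3$, and $\phi(y)=y+3$ otherwise. For $q\ge5$ they form a Latin rectangle, which extends to a Latin square by Hall's theorem. Let $\mu$ be uniform on its (row, column, entry) triples.

For any character, the first two rows show that $\chi_3(y+1)/\chi_3(y)$ is a constant $\omega$. The first and third rows give $\omega^2=\omega^3$. So $\chi_3$ is constant, and then so are $\chi_1$ and $\chi_2$. Apply (b).

**Corollary 4.** Let $C$ be the image of $\mathbb F_p^d$ under $k$ pairwise linearly independent linear forms. Apply Theorem 3 to
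$$P=C+\{0,e_1,\dots,e_k\},\tag{1}$$
where the $e_j$ are the unit vectors. Then $|P|\le(k+1)p^d$. For $p=2$ we can take $2^d\le2k$. ∎

## 2. Tools and credits

We use the PCP theorem and parallel repetition [AS, ALMSS, Raz] in the following form.

**Label Cover.** For every $\delta>0$ there are $R,R'$ for which the following is NP-hard. The input is a distribution on edges $(v,u,\pi)$ of a bipartite graph, with each $\pi:[R]\to[R']$ onto. A labeling $\sigma$ satisfies an edge if $\pi(\sigma(v))=\sigma(u)$. Distinguish instances in which all edges can be satisfied from those of value at most $\delta$.

Apart from textbook facts, the only other outside result we use is a theorem of [BKLM], stated in §4.1. It is needed only for the general case of Theorem 3, and not for Corollary 4.

Section 3 uses Khot's smooth Label Cover [Kh] and Håstad's randomized decoding [Hå]. It also uses the saving from large representation dimension, as in [Go, BK]. The new step compares two independent projections at a vertex and takes commutators between them.

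Section 4 uses Chan's direct sum [Ch] and, like [Hu], a code thickened by a Hamming ball. It uses layered Label Cover [DGKR] and the idea from [BK] of decoding between two later layers. The new steps are Lemma 8, whose induction is modelled on [Tao], and the use of a single hidden noisy summand.

Norms of functions are $L^2$ norms with respect to probability measures, unless indicated otherwise.

## 3. Proof of Theorem 1

### 3.1 Two decay lemmas

Consider a random element $K$ of a finite group of unitary matrices, with $\Pr[K=I]>0$. Call $K$ *mixing* if the group generated by its support has no invariant line.

**Lemma 5.** For each mixing $K$ there is $\kappa(K)<1$, depending only on its law, with the following property. If $K_1,\dots,K_n$ are independent random unitaries as above, and $w,w'$ are unit vectors in the tensor product, then
$$\mathbb E\,\big|\big\langle(\textstyle\bigotimes_b K_b)w,w'\big\rangle\big|\le\prod_{b:\,K_b\text{ mixing}}\kappa(K_b).$$

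*Proof.* Let $G_b$ be the group generated by the support of $K_b$. On matrices with the Hilbert–Schmidt inner product, define
$$\Phi_b(Z)=\mathbb E\,K_bZK_b^*,\qquad \Pi_b(Z)=\mathbb E_{g\in G_b}\,gZg^*.$$
Then $\Pi_b$ is an orthogonal projection and $\Phi_b\Pi_b=\Pi_b\Phi_b=\Pi_b$. The map $\Phi_b$ averages isometries, one of which is the identity. So it preserves the norm of $Z$ only if $\Pi_bZ=Z$. Therefore
$$0\preceq\Phi_b^*\Phi_b\preceq(1-c_b)I+c_b\Pi_b$$
for some $c_b\in(0,1]$. For non-mixing $K_b$, use $c_b=0$ instead.

Let $J$ contain each $b$ independently with probability $c_b$, and put $G_J=\prod_{b\in J}G_b$. Tensoring the inequalities gives
$$\Big(\mathbb E\,|\langle(\textstyle\bigotimes K_b)w,w'\rangle|^2\Big)^2\le\big\|(\textstyle\bigotimes\Phi_b)(ww^*)\big\|_{\rm HS}^2\le\mathbb E_J\,\mathbb E_{g\in G_J}|\langle gw,w\rangle|^2 .$$
The space is an orthogonal sum of irreducible $G_J$-spaces, each of dimension at least $2^{|J|}$. Write $w=\sum w_i$ accordingly. Schur orthogonality and the triangle inequality give
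$$\big(\mathbb E_g|\langle gw,w\rangle|^2\big)^{1/2}\le2^{-|J|/2}\sum_i\|w_i\|^2=2^{-|J|/2}.$$
Since $\mathbb E\,2^{-|J|}=\prod_b(1-c_b/2)$, we can take $\kappa(K_b)=(1-c_b/2)^{1/4}$. ∎

Call a 1-bounded function $\Lambda$ on a product of $m$ finite sets *split* if it is a product of unimodular functions of single arguments.

**Lemma 6.** For each non-split $\Lambda$ there is $\kappa(\Lambda)<1$ with the following property. Let the variables $y_j^b$ be independent and uniform, and write $y_j=(y_j^b)_b$. For 1-bounded functions $h_j$ and $\Lambda_b$,
$$\Big|\mathbb E\prod_{j\le m}h_j(y_j)\prod_b\Lambda_b(y_1^b,\dots,y_m^b)\Big|\le\prod_{b:\,\Lambda_b\text{ non-split}}\kappa(\Lambda_b).$$

*Proof.* View $\Lambda$ as the kernel of an operator between functions of its $j$th argument and functions of the other arguments. Let $\nu_j(\Lambda)$ be the operator norm. It is at most the Hilbert–Schmidt norm, which is at most $1$. If $\nu_j(\Lambda)=1$, then $\Lambda$ is unimodular and the operator has rank one. If this holds for every $j$, then $\Lambda$ is split.

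Operator norms multiply under tensor products, so the left side is at most $\prod_b\nu_j(\Lambda_b)$ for each $j$. Take $\kappa=(\nu_1\cdots\nu_m)^{1/m}$. ∎

### 3.2 One coordinate

The conclusion of Theorem 1 depends only on $\operatorname{supp}\mu$, so we may assume that $\mu$ is rational. Put $m=k-2$. Let $\mathcal B_j\subseteq L^2(\Sigma)$ be the space of functions constant on $j$-classes. The functions $\chi_j$ span $\mathcal B_j$, because they form a multiplicative group that separates the classes.

For $y\in\Sigma^m$, define
$$(T_yg)(x)=\mathbb E_\mu\big[g(x_k)\mid(x_1,\dots,x_m)=y,\ x_{k-1}=x\big].$$
This operator is doubly stochastic. By Birkhoff's theorem, $T_y=\mathbb E_{\gamma\sim\omega_y}U_\gamma$, where $\omega_y$ is a distribution on permutations and $U_\gamma g=g\circ\gamma$. The support of $\mu$ consists exactly of the tuples $(y,x,\gamma x)$ with $\gamma\in\operatorname{supp}\omega_y$.

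Rename the symbols in the last coordinate so that $\mathrm{id}\in\operatorname{supp}\omega_{y^0}$ for some $y^0$. Let $\Gamma$ be the group generated by the supports of all the $\omega_y$. It is transitive, since $x_{k-1}$ and $x_k$ are independent. Consequently, distinct $\Gamma$-invariant lines in $L^2(\Sigma)$ are orthogonal, and each is spanned by a unimodular function.

For a character $\chi$ and $\gamma\in\operatorname{supp}\omega_y$, we have
$$U_\gamma\overline{\chi_k}=\chi_1(y_1)\cdots\chi_m(y_m)\,\chi_{k-1}.$$
The case $(y,\gamma)=(y^0,\mathrm{id})$ shows that $\overline{\chi_k}$ is proportional to $\chi_{k-1}$. Hence $\chi_{k-1}$ spans an invariant line, on which $T_y$ acts by the scalar $\prod_{j\le m}\chi_j(y_j)/\chi_j(y_j^0)$. Call these lines *good*. They span $\mathcal B_{k-1}=\mathcal B_k$.

Extend them to an orthogonal decomposition $L^2(\Sigma)=\bigoplus_\rho H_\rho$ into irreducible $\Gamma$-spaces. Each remaining summand is either a *bad line* or *large*, meaning of dimension at least $2$. On any line $H_\rho$, write $\lambda_\rho(y)$ for the scalar by which $T_y$ acts.

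**Fact A.** If $H_\rho$ is a bad line, then $\lambda_\rho$ is not split.

To see this, let the unimodular function $\psi$ span $H_\rho$, and suppose $\lambda_\rho$ is split. Then $|\lambda_\rho(y)|=1$, so every $U_\gamma$ with $\gamma\in\operatorname{supp}\omega_y$ acts by $\lambda_\rho(y)$. Thus $\psi(x_k)=\lambda_\rho(y)\psi(x_{k-1})$ on $\operatorname{supp}\mu$. This gives a character with $\chi_{k-1}=\psi$, so the line is good.

**Fact B.** Suppose $H_\rho$ is not good, and fix $y_2,\dots,y_m$. As functions of $y_1$, the matrix entries of $T_y|_{H_\rho}$ lie in $\mathcal B_1^\perp$.

Indeed, for $g\in H_\rho$ and any character $\chi$,
$$\mathbb E_\mu[\chi_1(x_1)g(x_k)\mid x_2,\dots,x_{k-1}]=\prod_{1<j<k}\overline{\chi_j(x_j)}\cdot\langle g,\chi_k\rangle=0.$$

### 3.3 The reduction

Start from Label Cover with soundness $\delta$, and let $n$ be a large constant. A *big vertex* $\mathbf v=(v_1,\dots,v_n)$ consists of the left endpoints of $n$ independent edges. Its label set is $X=[R]^n$.

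To choose an edge at $\mathbf v$, choose a uniform *direction* $i\in[n]$ and a random edge $(v_i,u,\pi)$ at $v_i$. The other endpoint $\mathbf u$ is $\mathbf v$ with $v_i$ replaced by $u$. The projection applies $\pi$ in coordinate $i$.

This game is satisfiable in the Yes case. In the No case its value is at most $\delta$, as one sees by fixing $i$ and the other coordinates. Two distinct labels in $X$ have the same projection with probability at most $1/n$.

The variables are the entries of tables $f_{j,w}:\Sigma^{\text{labels}(w)}\to\Sigma$. Here $w$ ranges over the vertices $\mathbf u$ for $j\le m$, and over big vertices for $j=k-1,k$. Sample a constraint as follows.

1. Choose $\mathbf v$ and a tuple $e$ of $m$ independent edges $(\mathbf u_j,\pi_j)$ at $\mathbf v$. Put $w_j=\mathbf u_j$ for $j\le m$, and $w_{k-1}=w_k=\mathbf v$.
2. Choose independent uniform strings $x_j\in\Sigma^{\text{labels}(\mathbf u_j)}$ for $j\le m$. For $r\in X$, put $y(r)=(x_j(\pi_jr))_{j\le m}$.
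3. Independently for each $r\in X$, sample $(x_{k-1}(r),x_k(r))$ from $\mu$ conditioned on $y(r)$.
4. Choose independent uniform $\tau_j\in N_j$. The $j$th literal is $\tau_j\big(f_{j,w_j}(\tau_j^{-1}\circ x_j)\big)$.

If $\sigma$ satisfies all edges, set $f_{j,w}(x)=x(\sigma(w))$. Every answer then lies in $\operatorname{supp}\mu$.

### 3.4 Soundness

Let $\phi_j:\Sigma\to[-1,1]$, and suppose that at least one $\phi_j$ is *balanced*, meaning $\phi_j\in\mathcal B_j^\perp$. Let $\Theta$ be the expectation of $\prod_j\phi_j$ under the answer distribution. Given $\eta\in(0,1)$, we choose the parameters so that $|\Theta|\le3\eta$.

This suffices. Write the indicator of each symbol as its class average plus a balanced function. Expanding the product shows that each answer probability is within $2^k\cdot3\eta$ of its cell average.

Define
$$h_{j,w}(x)=\mathbb E_{\tau\in N_j}\,\phi_j\big(\tau(f_{j,w}(\tau^{-1}\circ x))\big).$$
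For a set $S$ of labels, let $h_{j,w}^S$ be the component of $h_{j,w}$ in the tensor product that has $\mathcal B_j^\perp$ at the labels in $S$ and $\mathcal B_j$ elsewhere.

If $\phi_j$ is balanced, then $h_{j,w}^\emptyset=0$. Indeed, if $b(x)$ depends only on the classes of the entries of $x$, a change of variables gives
$$\mathbb E[b\,h_{j,w}]=\mathbb E_x\big[b(x)\,\mathbb E_\tau\phi_j(\tau(f_{j,w}(x)))\big]=0.$$

Fix $\mathbf v$. Put $g=h_{k,\mathbf v}$ and $g'=h_{k-1,\mathbf v}$, and define the contractions
$$M_e=\mathbb E_{x_1,\dots,x_m}\Big[\prod_{j\le m}h_{j,\mathbf u_j}(x_j)\bigotimes_{r\in X}T_{y(r)}\Big],\qquad M=\mathbb E_eM_e.$$
Then $\Theta=\mathbb E_{\mathbf v}\langle Mg,g'\rangle$. Each $M_e$ preserves every space $H_\alpha=\bigotimes_{r\in X} H_{\alpha_r}$. Let $g_\alpha,g'_\alpha$ be the components in $H_\alpha$, and put $p_\alpha=\|g_\alpha\|\|g'_\alpha\|$. Then
$$\sum_\alpha p_\alpha\le1,\qquad|\Theta|\le\mathbb E_{\mathbf v}\sum_\alpha p_\alpha\,\|M|_{H_\alpha}\|.\tag{2}$$

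For a given $\alpha$, let $S_1$ be the set of labels carrying bad lines and $S_2$ the set carrying large spaces. Put $S=S(\alpha)=S_1\cup S_2$. For unit vectors $w,w'\in H_\alpha$, and abbreviating $h_j=h_{j,\mathbf u_j}(x_j)$, we have two formulas:
$$\langle M_ew,w'\rangle=\mathbb E\Big[\prod_jh_j\cdot\big\langle(\textstyle\bigotimes_rU_{\gamma_r})w,w'\big\rangle\Big],\tag{3}$$
$$\langle M_ew,w'\rangle=\mathbb E\Big[\prod_jh_j\cdot\prod_{r\notin S_2}\lambda_{\alpha_r}(y(r))\cdot Z\Big].\tag{4}$$
In (3), the $\gamma_r\sim\omega_{y(r)}$ are independent given the $x_j$. In (4), $Z$ is a 1-bounded function of $(y(r))_{r\in S_2}$.

**Step 1: terms with $S=\emptyset$ vanish.** If $\phi_{k-1}$ or $\phi_k$ is balanced, then $p_\alpha=0$. Otherwise, (4) factors into expectations of each $h_j$ against a function of the classes of $x_j$. The balanced factor is zero.

**Step 2: decay under injective projections.** There is $\kappa<1$, depending only on $\mu$, such that
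$$\|M_e|_{H_\alpha}\|\le\kappa^{|S|/2}\quad\text{if all }\pi_j\text{ are injective on }S.\tag{5}$$

In (3), the lines contribute only phases. The permutations $\gamma_r$ for $r\in S_2$ are independent with law $\mathbb E_y\omega_y$. The support of this law contains the identity and generates $\Gamma$. Lemma 5 gives the bound $\kappa^{|S_2|}$.

In (4), fix all variables except the $x_j(\pi_jr)$ with $r\in S_1$. Then $Z$ is constant. The good factors are split, so they can be absorbed into the $h_j$. Fact A and Lemma 6 give the bound $\kappa^{|S_1|}$. The smaller of the two bounds proves (5).

**Step 3: very large $S$.** We show that there is $\kappa_R\in(0,1)$, depending on $\mu$ and $R$ but not on $n$, such that
$$\|M|_{H_\alpha}\|^2\le 2m^2/n+\kappa_R^{|S_2|/R^{2m}},\tag{6}$$
$$\|M|_{H_\alpha}\|\le 2m^2/n+\kappa_R^{|S_1|/R^m-|S_2|}.\tag{7}$$

Any $s\le2m$ independent edges have distinct directions except with probability at most $2m^2/n$. When they do, partition $X$ into *boxes*. Two labels share a box if they agree outside the $s$ directions and lie in the same fibre of the base projection in each of those directions.

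A box is a product of $s$ fibres and has at most $R^s$ labels. Each fibre of one of the $s$ projections on $X$ is an axis-parallel line in a box. So different boxes involve disjoint sets of variables.

To prove (6), write $\|Mw\|^2=\mathbb E_{e,e'}\langle M_ew,M_{e'}w\rangle$, and suppose the $2m$ directions are distinct. Expanding both operators as in (3) gives
$$|\langle M_ew,M_{e'}w\rangle|\le\mathbb E\,|\langle(\textstyle\bigotimes_bK_b)w,w\rangle|,\qquad K_b=\bigotimes_{r\in b}\big(U_{\gamma'_r}^{-1}U_{\gamma_r}\big)\big|_{H_{\alpha_r}}.$$
Here $b$ runs over boxes. The $K_b$ are independent, and each equals $I$ with positive probability.

We claim that $K_b$ is mixing if $b$ contains some $r\in S_2$. Write $b=B\times B'$ according to the directions of $e$ and $e'$, and write $r=(a,a')$.

With positive probability, $y(\cdot)$ equals any prescribed $y$ throughout the slice $B\times\{a'\}$ and equals $y^0$ on the rest of $b$. Hence the support of $K_b$ contains each generator of $\Gamma$ acting simultaneously on that slice and trivially elsewhere. The group generated by the support therefore contains all of $\Gamma$ acting on that slice. The same holds for the slice $\{a\}\times B'$.

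The two slices meet only at $r$. Taking commutators, the group contains $[\Gamma,\Gamma]$ acting at $r$ alone. These commutators would fix any invariant line pointwise, so $[\Gamma,\Gamma]$ would fix a nonzero vector of $H_{\alpha_r}$. By normality and irreducibility, it would then act trivially on $H_{\alpha_r}$, forcing dimension one. This proves the claim.

For fixed $R$, only finitely many laws of $K_b$ occur. At least $|S_2|/R^{2m}$ boxes meet $S_2$. Lemma 5 gives (6).

To prove (7), use the boxes of a single tuple $e$ with distinct directions. In (4), fix the variables of all boxes meeting $S_2$. At least $|S_1|/R^m-|S_2|$ other boxes meet $S_1$. For such a box, consider
$$\Lambda_b=\prod_{r\in b}\lambda_{\alpha_r}(y(r)),$$
whose $j$th argument consists of the variables of $x_j$ in that box.

This function is not split. If some factor is not unimodular, then neither is $\Lambda_b$. Otherwise, take $r\in b\cap S_1$. By Fact A, $\lambda_{\alpha_r}$ has a multiplicative second difference different from $1$ in some two arguments $j\ne j'$. Only the factor at $r$ depends on both $x_j(\pi_jr)$ and $x_{j'}(\pi_{j'}r)$. So $\Lambda_b$ has the same nontrivial second difference.

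Again only finitely many functions $\Lambda_b$ occur, and Lemma 6 gives (7).

**Step 4: small $S$.** If $\pi_1$ is injective on $S$, then
$$\|M_e|_{H_\alpha}\|\le\big\|h_{1,\mathbf u_1}^{\pi_1(S)}\big\|.\tag{8}$$

To see this, fix $x_2,\dots,x_m$, and consider $\langle(\bigotimes_rT_{y(r)})w,w'\rangle$ as a 1-bounded function of $x_1$. A variable $x_1(l)$ with $l\notin\pi_1(S)$ enters through a scalar function in $\mathcal B_1$. If $l\in\pi_1(S)$, it enters through such a scalar times a single non-good operator. By Fact B, the matrix entries of this product lie in $\mathcal B_1^\perp$. So the function lies in the component indexed by $\pi_1(S)$, and Cauchy–Schwarz gives (8).

**Step 5: parameters and decoding.** Choose $D$ with $\kappa^{D/2}\le\eta$, and put $\delta=\eta^2/D$. This determines $R$.

By (6) and (7), there is $D'\ge D$, independent of $n$, such that $\|M|_{H_\alpha}\|\le\eta$ whenever $|S|>D'$ and $n\ge4m^2/\eta^2$. Here we use (6) if $|S_2|$ exceeds a suitable constant, and (7) otherwise.

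Choose such an $n$ with $m(D')^2/n\le\eta$ as well. For $|S|\le D'$, all the $\pi_j$ are then injective on $S$ except with probability at most $\eta$. From (2), (5) and (8),
$$|\Theta|\le2\eta+\Delta,\qquad\Delta=\mathbb E_{\mathbf v,(\mathbf u,\pi)}\sum_{0<|S(\alpha)|\le D}p_\alpha\big\|h_{1,\mathbf u}^{\pi(S(\alpha))}\big\|.$$

Label $\mathbf v$ by choosing $\alpha$ with probability $p_\alpha$ and then a uniform element of $S(\alpha)$. Label $\mathbf u$ by choosing a set $S'$ with probability $\|h_{1,\mathbf u}^{S'}\|^2$ and then any element of it. Use arbitrary labels in the remaining cases.

By Cauchy–Schwarz, this labeling satisfies a random edge with probability at least $\Delta^2/D$. Hence $\Delta\le\sqrt{D\delta}=\eta$, and $|\Theta|\le3\eta$. ∎

## 4. Proof of Theorem 3

The verifier adds up $n$ independent tests. Honest answers lie in $C$ in all but one of them, and in $P$ in the remaining one. Their sum therefore always lies in $P$. No single queried table can tell which test is the exceptional one.

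In this section, "character" has its usual meaning for abelian groups. A character $\beta$ of $A^X$ has a *support*, the set of coordinates on which it is nontrivial. Its *degree* is the size of that set. The noise operator $N=N_\gamma$ multiplies Fourier coefficients of degree $d$ by $(1-\gamma)^d$. It is an averaging operator.

### 4.1 The predicate supplies noise

**Lemma 7.** There is a rational distribution $\nu$ on $P$, with uniform marginals, with the following property. For every $\eta>0$ there is $\gamma>0$ such that, for every finite $X$, every $j$, and all 1-bounded $g_i$, the function
$$F(y)=\mathbb E_{x\sim\nu^X}\Big[\prod_{i\ne j}g_i(x_i)\,\Big|\,x_j=y\Big]$$
satisfies $\|F-N_\gamma F\|\le\eta$.

*Proof for the predicates (1).* Let $\nu$ be the law of $c+e$, where $c\in C$ and $e\in\{0,e_1,\dots,e_k\}$ are independent and uniform. Let $g$ have all its Fourier mass in degrees above $D$.

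Put $J=\{r:e(r)\in\{0,e_j\}\}$. Condition on $J$, on all the codewords $c(r)$, and on $e$ outside $J$. This fixes $x_i$ for $i\ne j$. Averaging over $e$ on $J$ multiplies $\hat g(\beta)$ by a number of modulus at most $\cos(\pi/p)^{|J\cap\operatorname{supp}\beta|}$. Since $c_j$ is uniform and independent of $J$, Parseval gives
$$|\mathbb E\,gF|^2\le\Big(1-\frac{2\sin^2(\pi/p)}{k+1}\Big)^D\|g\|^2.$$
For large $D$, the part of $F$ above degree $D$ thus has norm at most $\eta/2$. Take $\gamma=\eta/(2D)$.

*Proof in general.* Take $\nu$ uniform on $P$. Its marginals are uniform because $P+C=P$.

An *abelian embedding* is a tuple of maps $\sigma_j$ from $A$ to an abelian group, not all constant, with $\sum_j\sigma_j(x_j)$ constant on $P$. We first show that there is none.

For $c\in C$, replace every $\sigma_j$ by its difference in direction $c_j$. The new maps sum to zero on $P$. Fix $j$, and do this once for each $i\ne j$, using a codeword with $c_i=0$ and $c_j$ arbitrary. This annihilates every map except the $j$th. So all $(k-1)$-fold differences of $\sigma_j$ vanish.

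There is therefore a largest $d\ge1$ such that some $d$-fold difference of some $\sigma_j$ is nonzero. After taking $d-1$ differences along suitable codewords, all the maps are affine and one is nonconstant. A nonzero homomorphism on $A^k$ is then constant on $P$. This contradicts the assumption that $P-P$ generates $A^k$.

We now apply [BKLM, Theorem 1]. For a distribution $\nu$ with uniform marginals and no abelian embedding, it says:

> For every $\varepsilon'>0$ there is $\delta'>0$ such that, if 1-bounded functions $f_i$ satisfy $|\mathbb E_{\nu^X}\prod_i f_i(x_i)|\ge\varepsilon'$, then $\langle f_i,N_{\delta'}f_i\rangle\ge\delta'$ for every $i$.

It is stated there for sufficiently large $|X|$, which dummy coordinates ensure.

Take $\varepsilon'=\eta^2/2$, $f_i=g_i$ for $i\ne j$, and $f_j=\overline{(F-N_\gamma F)}/2$. For small $\gamma$,
$$\langle f_j,N_{\delta'}f_j\rangle\le\max_d\,(1-\delta')^d(\gamma d)^2<\delta'.$$
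Hence $\|F-N_\gamma F\|^2\le\langle F,F-N_\gamma F\rangle<\eta^2$. ∎

### 4.2 Correlations along a chain of subgroups

Let $V$ be a finite abelian group and $m\ge2$. Let $\mathcal D_m(V)$ be the convex hull of the functions
$$F(y)=\mathbb E_{z\in V^m}\Big[\prod_{j=1}^mG_j(z)\,\Big|\,z_1+\dots+z_m=y\Big],\tag{9}$$
where $G_j$ is 1-bounded and does not depend on $z_j$. We need three properties.

**(D1)** Restriction to a subgroup $V'$ maps $\mathcal D_m(V)$ into $\mathcal D_m(V')$. To see this, condition on the cosets $z_j+V'$ and choose representatives that sum to zero.

**(D2)** For $F\in\mathcal D_m(V)$, we have $|\mathbb E\,fF|\le\|f\|_{U^m}$, the Gowers norm. This follows by applying Cauchy–Schwarz once in each $z_j$.

**(D3)** If $x$ is uniform in $C^X$ and the $g_j$ are 1-bounded, then
$$y\mapsto\mathbb E\Big[\prod_{j\ge2}g_j(x_j)\,\Big|\,x_1=y\Big]$$
belongs to $\mathcal D_{k-1}(A^X)$.

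For (D3), choose maps $s_j:A\to C$ with $s_j(a)_1=a$ and $s_j(a)_j=0$, and apply them coordinatewise. Put $x=x^0+\sum_{j\ge2}s_j(z_j)$, where $x^0\in C^X$ is uniform subject to $x^0_1=0$. Given $z$, the element $x$ is uniform subject to $x_1=\sum z_j$. For fixed $x^0$, the string $x_j$ does not depend on $z_j$.

**Lemma 8.** For $m\ge2$ and $\varepsilon\in(0,1)$ there is $K(m,\varepsilon)$ with the following property. Let $V\ge V_1\ge\dots\ge V_\ell$ be finite abelian groups. Let $\chi_t$ be a character of $V_t$, and suppose $\chi_s|_{V_t}\ne\chi_t$ whenever $s<t$. Then every $F\in\mathcal D_m(V)$ satisfies
$$\sum_{t=1}^\ell|\mathbb E_{V_t}F\chi_t|\le\varepsilon\ell+K(m,\varepsilon).$$

*Proof.* By convexity, assume that $F$ has the form (9). We induct on $m$.

For $m=2$, the function $F$ is a convolution, so $\sum_\psi|\hat F(\psi)|\le1$. The expectation $\mathbb E_{V_t}F\chi_t$ is the sum of $\hat F(\psi)$ over the characters $\psi$ of $V$ that extend $\overline{\chi_t}$. These sets of characters are disjoint for different $t$. So $K=1$ works.

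Let $m\ge3$. It suffices to bound the number of terms exceeding $\varepsilon$. Discard the other indices, so that all terms exceed $\varepsilon$. We must bound $\ell$.

For a function $G$ of $z_1,\dots,z_{m-1}$, let $F_G$ be (9) with $G_m$ replaced by $G$. Put $\Lambda_t(G)=\mathbb E_{V_t}F_G\chi_t$.

Let $\mathcal A_t$ consist of the functions on $V^{m-1}$ that, on each coset of $V_t^{m-1}$, have the form $\prod_{j<m}\phi_j$, where $\phi_j$ is 1-bounded and does not depend on $z_j$. Then $\mathcal A_1\subseteq\mathcal A_2\subseteq\cdots$. We make two observations.

*(i) $\Lambda_t(G)$ is an average of inner products $\langle G,\phi\rangle$ with $\phi\in\mathcal A_t$.*

Fix coset representatives for $V_t$, and let $r_j$ represent $z_j+V_t$ for $j<m$. Write $z_m=w-\sum_{j<m}r_j$. Then $w$ is uniform in $V_t$ and independent of $z_1,\dots,z_{m-1}$. For fixed $w$, and on a fixed coset, $G$ is multiplied by
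$$\chi_t(w)\prod_{j<m}\chi_t(z_j-r_j)\prod_{j<m}G_j(z).$$
Here $z_m$ is constant. Since $m-1\ge2$, each factor omits at least one of $z_1,\dots,z_{m-1}$, as required.

*(ii) If $G\in\mathcal A_s$, then $F_G|_{V_s}\in\mathcal D_{m-1}(V_s)$.*

Condition on the cosets $z_j+V_s$. Write $z_j=r_j+w_j$, with $\sum r_j=0$ and $w_j\in V_s$. Absorb the factors $\phi_j$ of $G$ into the $G_j$, and condition also on $w_m$. The tuple $(w_1+w_m,w_2,\dots,w_{m-1})$ is then uniform subject to having sum $y$. The law of the conditioned data does not depend on $y\in V_s$. This proves (ii).

Put $M=4/\varepsilon^2$ and $K'=K(m-1,\varepsilon/(4M))$. Choose an integer $B>4MK'/\varepsilon$. Starting from $G^{(0)}=0$, we construct functions $G^{(i)}$ such that:

- $G^{(i)}$ is a linear combination of $i$ members of $\mathcal A_{iB}$, with coefficients of modulus at most $1$;
- $\|G_m-G^{(i)}\|^2\le1-i\varepsilon^2/4$.

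The second condition forces $i\le M$. Suppose $G^{(i)}$ has been constructed and $(i+1)B\le\ell$. By (ii) and the induction hypothesis,
$$\sum_{iB<t\le(i+1)B}|\Lambda_t(G^{(i)})|\le M\Big(\frac{\varepsilon B}{4M}+K'\Big)<\frac{\varepsilon B}2.$$
So $|\Lambda_t(G_m-G^{(i)})|>\varepsilon/2$ for some $t$ in this range. By (i), there is $\phi\in\mathcal A_{(i+1)B}$ such that $c=\langle G_m-G^{(i)},\phi\rangle$ satisfies $\varepsilon/2<|c|\le1$. Put $G^{(i+1)}=G^{(i)}+c\phi$. This lowers the squared error by at least $|c|^2$.

The construction cannot continue beyond $M$ steps, so $\ell<(M+1)B$. ∎

The next lemma is essentially due to Austrin and Mossel [AM]. We include a short proof.

**Lemma 9.** For $m\ge2$, $D$ and $\tau>0$, there is $\theta>0$ with the following property. If $f:A^X\to\mathbb C$ has degree at most $D$, $\|f\|\le1$ and $\max|\hat f|\le\theta$, then $\|f\|_{U^m}\le\tau$.

*Proof.* We use hypercontractivity [OD, Chapter 10]: a function of degree at most $d$ satisfies $\|f\|_q\le c(A,d,q)\|f\|_2$. Implied constants below depend only on $A,D,m$.

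Let $\phi$ have bounded degree. Put $b=|\hat\phi|^2$ and $\Delta_h\phi(x)=\phi(x+h)\overline{\phi(x)}$. The coefficient
$$\widehat{\Delta_h\phi}(\xi)=\sum_\alpha\hat\phi(\alpha)\overline{\hat\phi(\alpha\bar\xi)}\,\alpha(h)$$
has bounded degree as a function of $h$. Hypercontractivity and Young's inequality give
$$\|\phi\|_{U^3}^8=\sum_\xi\mathbb E_h|\widehat{\Delta_h\phi}(\xi)|^4\lesssim\sum_\xi\Big(\sum_\alpha b(\alpha)b(\alpha\bar\xi)\Big)^2\le\|\phi\|^4\|\phi\|_{U^2}^4\le\|\phi\|^6\|\phi\|_{U^2}^2.$$
For $2\le s<m$, apply this to $\phi=\Delta_{h_1}\cdots\Delta_{h_{s-2}}f$ and average over the $h_i$. Hölder's inequality and hypercontractivity give $\mathbb E\|\phi\|^{12}\lesssim1$. Cauchy–Schwarz then yields
$$\|f\|_{U^{s+1}}^{2^{s+1}}\lesssim\big(\mathbb E\|\phi\|_{U^2}^4\big)^{1/2}=\|f\|_{U^s}^{2^{s-1}}.$$
Iterate, starting from $\|f\|_{U^2}^4=\sum|\hat f|^4\le\theta^2$. ∎

### 4.3 Layered Label Cover

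Given integers $L>\ell$, sample $L+\ell$ independent Label Cover edges $(v_i,u_i,\pi_i)$. They define a *path* with vertices
$$w_t=(u_1,\dots,u_t,v_{t+1},\dots,v_{L+\ell}).$$
The vertex $w_t$ lies in *layer* $t$ and has the product label set $X_t$. For $s<t$, let $\pi_{s,t}:X_s\to X_t$ apply $\pi_i$ in the coordinates $s<i\le t$. These maps are onto and compose consistently.

In the Yes case, one labeling satisfies all these projections. In the No case, for fixed $s<t$, any labeling satisfies $\pi_{s,t}$ with probability at most $\delta$. To see this, fix all edges except the $t$th.

**Lemma 10.** For $\gamma,\tau\in(0,1)$ there are $\ell$ and $\delta$ such that the following holds in the No case, for every $L$ and $s\in[L]$. For each vertex $w$, let $h_w$ be a 1-bounded function of mean zero on $A^{\text{labels}(w)}$, and let $F_w\in\mathcal D_{k-1}(A^{\text{labels}(w)})$. Then
$$\mathbb E_{\text{path}}\ \mathbb E_{s<t\le s+\ell}\ \Big|\mathbb E_y\,(N_\gamma h_{w_t})(y)\,F_{w_s}(y\circ\pi_{s,t})\Big|\le\tau.$$

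*Proof.* Choose $D$ with $(1-\gamma)^D\le\tau/4$. Take $\theta\le 1$ from Lemma 9 for $k-1$, $D$ and $\tau/4$. Let $\mathcal L(w)$ be the set of characters of degree at most $D$ whose coefficient in $N_\gamma h_w$ has modulus greater than $\theta$. It has at most $\theta^{-2}$ members, all nontrivial.

Fix a path and put $F=F_{w_s}$. The subgroups $V_t=\{y\circ\pi_{s,t}\}\cong A^{X_t}$ of $A^{X_s}$ form a decreasing chain. Split $N_\gamma h_{w_t}$ into its part above degree $D$, its listed part, and the remainder. By (D1), (D2) and Lemma 9, the absolute value in the statement is at most
$$\frac\tau2+\theta^{-2}\max_{\beta\in\mathcal L(w_t)}|\mathbb E_{V_t}F\beta|,\tag{10}$$
where an empty maximum is zero.

Let $I(w)$ be the union of the supports of the members of $\mathcal L(w)$. Then $|I(w)|\le D\theta^{-2}$. Say that the path has a *collision* if $\pi_{t,t'}(I(w_t))$ meets $I(w_{t'})$ for some $s<t<t'\le s+\ell$. Labeling each $w$ at random from $I(w)$ shows that collisions have probability at most $\ell^2D^2\theta^{-4}\delta$.

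Suppose there is no collision. For each nonempty list, let $\beta_t$ attain the maximum in (10). For $t<t'$, the restriction of $\beta_t$ to $V_{t'}$ is supported in $\pi_{t,t'}(I(w_t))$. The character $\beta_{t'}$ has nonempty support outside that set. So the two differ, and Lemma 8 applies.

Take $\varepsilon=\tau\theta^2/8$ and $\ell\ge K(k-1,\varepsilon)/\varepsilon$. The average of (10) over $t$ is then at most $3\tau/4$. Finally, choose $\delta$ so that collisions have probability at most $\tau/4$. ∎

### 4.4 The reduction

A *round* gives each of $k$ players a vertex $w$ and a string in $A^{\text{labels}(w)}$. There are two kinds.

**Ordinary round.** Choose a uniform *type* $j\in[k]$, a random path, a uniform $s\in[L]$, and a uniform $t\in\{s+1,\dots,s+\ell\}$. Player $j$ receives $w_t$ and a uniform $y\in A^{X_t}$. The other players receive $w_s$. To form their strings, choose independently for each $r\in X_s$ a uniform element of $C$ whose $j$th entry is $y(\pi_{s,t}r)$.

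Each player's vertex has the same law, which we call $\mathcal W$. Since $C$ projects onto every pair of coordinates, each player's string is uniform even when conditioned on the type, the path, $s$ and $t$.

**Noise round.** Give all players one vertex $w\sim\mathcal W$. Sample their strings from $\nu^{\text{labels}(w)}$, with $\nu$ from Lemma 7.

A single player's data have the same law in the two kinds of round.

To sample a constraint, choose $i_0\in[n]$ uniformly and run $n$ independent rounds. Round $i_0$ is a noise round, and the others are ordinary. Player $j$ receives vertices $\mathbf w_j=(w_j^1,\dots,w_j^n)$ and strings $\mathbf x_j=(x_j^1,\dots,x_j^n)$.

There is a variable $f_j(\mathbf w,\mathbf x)\in A$ for each possible view of player $j$. The $j$th literal is
$$f_j(\mathbf w_j,\mathbf x_j+\mathbf a)-\sum_ia_i.$$
Here $\mathbf a\in A^n$ is uniform and independent for each player, and $\mathbf x_j+\mathbf a$ adds $a_i$ to every entry of $x_j^i$. All parameters are constants, so the instance has polynomial size.

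**Completeness.** For a satisfying labeling $\sigma$, put $f_j(\mathbf w,\mathbf x)=\sum_ix^i(\sigma(w^i))$. The answer is a sum of $n-1$ elements of $C$ and one element of $P$. So it lies in $P$.

### 4.5 Soundness

Fix $\eta\in(0,1)$. Choose the parameters in this order:

1. $\gamma$ from Lemma 7;
2. an integer $M\ge\eta^{-2}$;
3. $\ell$ and $\delta$ from Lemma 10, with $\tau=2^{-M}\eta$;
4. $L$ and $n$ so large that $4^Mk^2(2/n+\ell/L)\le\eta^2$.

We show that, in the No case, every nontrivial character $(\chi_1,\dots,\chi_k)$ of $A^k$ has expectation of modulus at most $4\eta$ under the answer distribution. For small $\eta$, Fourier inversion then proves the theorem.

By symmetry, assume $\chi_1\ne1$. Let $g_j(\mathbf w,\mathbf x)$ be the average over $\mathbf a$ of $\chi_j$ applied to the $j$th literal. Adding a constant $a$ to one string $x^i$ multiplies $g_1$ by $\chi_1(a)$. So $g_1$ has mean zero in each string when everything else is fixed.

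We must bound $\Lambda(g_1)$, where
$$\Lambda(G)=\mathbb E\Big[G(\mathbf w_1,\mathbf x_1)\prod_{j\ge2}g_j(\mathbf w_j,\mathbf x_j)\Big].$$
Player 1's view consists of $\mathbf w_1\sim\mathcal W^n$ and uniform strings. It is independent of $i_0$.

Let $N_i$ apply $N_\gamma$ to the $i$th string, and put $\bar N=\frac1n\sum_iN_i$. For fixed $\mathbf w_1$, these are Fourier multipliers with values in $[0,1]$. Write
$$g_1=G+\bar Ng',\qquad G=(I-\bar N)^Mg_1,\qquad g'=\sum_{a=0}^{M-1}(I-\bar N)^ag_1.$$
Then $\|G\|\le1$ and $\|g'\|_\infty\le2^M$. Also, $g'$ has mean zero in each string.

**The term $G$.** Condition on $i_0$, on all other rounds, and on the vertex of the noise round. The remaining expectation is $\mathbb E[GF]$, with $F$ as in Lemma 7. Its modulus is at most $\|N_{i_0}G\|+\eta\|G\|$, with the norms taken over the $i_0$th string.

Now average, using that $i_0$ is independent of player 1's view:
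$$|\Lambda(G)|\le\Big(\frac1n\sum_i\|N_iG\|^2\Big)^{1/2}+\eta\le\langle G,\bar NG\rangle^{1/2}+\eta\le2\eta.\tag{11}$$
The last step uses $\lambda(1-\lambda)^{2M}\le1/(2M)$ for $\lambda\in[0,1]$.

**The term $\bar Ng'$.** Let $b_i=k$ if round $i$ is ordinary of type 1, and $b_i=0$ otherwise. Then
$$\bar Ng'=\frac1n\sum_i(1-b_i)N_ig'+\frac1n\sum_ib_iN_ig'.\tag{12}$$
We show that each sum contributes at most $\eta$ to $\Lambda$.

For the first sum, condition on $\mathbf w_1$ and $i_0$. The $b_i$ are then independent. Call $i$ *regular* if $i\ne i_0$ and $w_1^i$ lies in one of the layers $\ell+1,\dots,L$.

Both $s$ and $t$ take each of these values with probability exactly $1/L$. Given its layer, the law of a vertex does not depend on the type. So a regular round has type 1 with conditional probability $1/k$, and $\mathbb E\,b_i=1$. The number $z$ of irregular indices satisfies $\mathbb E\,z\le1+n\ell/L$.

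For any fixed $\lambda_i\in[0,1]$, cross terms involving a regular index vanish, and hence
$$\mathbb E_b\Big|\frac1n\sum_i(1-b_i)\lambda_i\Big|^2\le\frac{k^2(n+z^2)}{n^2}\le\frac{k^2(1+z)}n.$$
The strings $\mathbf x_1$ are uniform even given the $b_i$. Apply Parseval, taking $\lambda_i$ to be the multiplier of $N_i$ at each character. The first sum in (12) then has mean square at most $4^Mk^2(2/n+\ell/L)\le\eta^2$. Its contribution is at most $\eta$.

For the second sum, fix $i$. Condition on $b_i=k$, on $i_0$, and on all other rounds. The event $b_i=k$ has probability at most $1/k$, which cancels the weight $k$.

As a function of player 1's data in round $i$, the function $2^{-M}g'$ is a family $h_w$ of 1-bounded functions of mean zero. By (D3), the conditional expectation of $\prod_{j\ge2}g_j$, given the path, the layers and player 1's string $y$, has the form $F_{w_s}(y\circ\pi_{s,t})$. Here $F_{w_s}\in\mathcal D_{k-1}(A^{X_s})$ depends only on $w_s$. Lemma 10 bounds the conditional expectation of $(N_ig')\prod_{j\ge2}g_j$ by $2^M\tau=\eta$. Averaging over $i$, the second sum contributes at most $\eta$.

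Together with (11), this gives $|\Lambda(g_1)|\le4\eta$. ∎
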